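\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ulim}{\lim\nolimits_{\mathcal{U}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Irregular separated nets in homogeneous spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

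\begin{document}
\maketitle

\begin{abstract}
Gromov asked in which spaces all separated nets are bilipschitz equivalent. We answer this question for every non-compact, connected, homogeneous Riemannian manifold. All nets are equivalent if the manifold is non-amenable or quasi-isometric to a line, and otherwise they fall into continuum many classes. The latter also holds in every polycyclic group which is not virtually cyclic. Among such spaces of exponential growth, non-equivalent nets were known only in special cases in which the quasi-isometries have been classified. We need no such classification. Instead we obtain non-realisable densities by running the stretching dichotomy of Burago and Kleiner on the set of invariant means.
\end{abstract}

\section{Introduction}
A subset $N$ of a metric space $M$ is a \emph{separated net} if distances between distinct points of $N$ are bounded away from zero and $\dist(\cdot,N)$ is bounded on $M$. Two separated nets of the same space are always quasi-isometric, and Gromov~\cite{Gro} asked when they have to be bilipschitz equivalent. Whyte~\cite{Why} showed that they are equivalent in every non-amenable space of bounded geometry.

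Amenable spaces have been treated one family at a time. Burago and Kleiner~\cite{BK} and McMullen~\cite{McM} found non-equivalent nets in $\R^d$, $d\geq2$, and Magazinov~\cite{Mag} found continuum many; see \cite{SS} for a recent account of the Euclidean theory. Dymarz, Kelly, Li and Lukyanenko~\cite{DKLL} obtained non-equivalent nets in nilpotent Lie groups. For groups of exponential growth, Dymarz~\cite{Dym} treated lamplighter groups. Dymarz and Navas~\cite{DN} treated lattices in $\mathrm{Sol}$, lattices in certain abelian-by-abelian groups of higher rank, and the solvable Baumslag--Solitar groups. The arguments of \cite{Dym,DN} start from an explicit description of all quasi-isometries of the group, such as that of Eskin, Fisher and Whyte~\cite{EFW}, and so they are confined to groups for which such a description is available.

We settle Gromov's question for all homogeneous manifolds. Amenability is meant in the metric sense recalled in Section~\ref{s:def}.

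\begin{thm}\label{thm:main}
Let $M$ be a non-compact, connected, homogeneous Riemannian manifold.
\begin{enumerate}[(i)]
\item If $M$ is non-amenable or quasi-isometric to $\R$, then all separated nets of $M$ are bilipschitz equivalent.
\item In every other case $M$ contains $2^{\aleph_0}$ pairwise bilipschitz non-equivalent separated nets.
\end{enumerate}
\end{thm}

Part (i) consists of Whyte's theorem and an elementary observation; our contribution is part (ii). It applies to every connected, amenable, unimodular Lie group which is not quasi-isometric to a point or a line, whether or not the group has a lattice. It has the following counterpart for discrete groups.

\begin{thm}\label{thm:poly}
Let $\Gamma$ be a virtually polycyclic group with a word metric, and suppose that $\Gamma$ is not virtually cyclic. Then $\Gamma$ contains $2^{\aleph_0}$ pairwise bilipschitz non-equivalent separated nets. In particular, some separated net of $\Gamma$ is not bilipschitz equivalent to $\Gamma$.
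\end{thm}

For instance, this covers $\Z^n\rtimes_A\Z$ for every $n\geq1$ and every $A\in \mathrm{GL}_n(\Z)$.

\subsection*{Non-realisable densities.}
Both theorems reduce to a statement about \emph{triangulable} groups, that is, simply connected solvable Lie groups for which all the operators $\ad Z$ have only real eigenvalues. We equip such a group $G$ with a left invariant Riemannian metric and write $\leb$ for its volume measure. A \emph{density} is a Borel function $G\to[1,2]$.

\begin{thm}\label{thm:dens}
Let $G$ be a unimodular triangulable group of dimension at least two. There is a family of $2^{\aleph_0}$ densities, one of them the constant $1$, such that for distinct members $\rho,\rho'$ no Borel bijection $f\colon G\to G$ satisfying
\begin{equation}\label{eq:push}
f_\sharp(\rho\leb)=\rho'\leb
\end{equation}
is a quasi-isometry.
\end{thm}

\subsection*{Connection to the Euclidean argument.}
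The idea of the proof is the dichotomy which originates in \cite{BK} and is isolated and refined by Dymond, Kalu\v za and Kopeck\'a~\cite{DKK} and by Dymond and Kalu\v za~\cite[Sec.~4]{DK}. Consider a bilipschitz mapping on a long row of cubes. Either adjacent cubes have images which are almost translates of each other, and so have almost equal volume, or some short segment is stretched by a definite amount more than the whole row. An oscillating density excludes the first alternative. If the oscillation is repeated on smaller and smaller scales, the stretch eventually exceeds the Lipschitz constant.

Under exponential growth this argument breaks down, because balls need not have small boundary and the stretch along one segment says little about parallel segments. We replace cubes by invariant means, and the stretch of a segment by the mean derivative of the abelianised mapping in a fixed direction. The comparison of volumes is replaced by an exact formula, `volume equals stretch times flux', which holds for extreme means (Lemma~\ref{l:volume}). It is derived from Delorme's theorem on reduced cohomology; the use of that theorem to study quasi-isometries is due to Shalom~\cite{Sha}. The thin neighbourhoods of segments which carry the next scale are replaced by the supports of certain weights (Lemma~\ref{l:weight}). The Euclidean and nilpotent cases are not assumed, and are reproved along the way.

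\section{Preliminaries and Notation.}\label{s:def}
The closed ball with centre $x$ and radius $r$ is $B(x,r)$. A mapping $f$ between metric spaces is an \emph{$L$-quasi-isometry} if its image is $L$-dense and
\[
L^{-1}\dist(x,y)-L\leq\dist(f(x),f(y))\leq L\dist(x,y)+L\qquad\text{for all }x,y.
\]
We fix a non-principal ultrafilter $\mathcal U$ on $\N$ and write $\ulim$ for limits along it. The average of a periodic function $p\colon\R\to\R$ over a period is $\bar p$.

A uniformly separated metric space has \emph{bounded geometry} if, for each $r$, its balls of radius $r$ have boundedly many points. Finitely generated groups and separated nets of homogeneous Riemannian manifolds are examples. Such a space is \emph{amenable} if it has non-empty finite subsets $F_n$ whose $D$-neighbourhoods have $(1+o(1))\#F_n$ points for every $D$. This property is invariant under quasi-isometries, and we call a homogeneous manifold amenable if its separated nets are. For a connected Lie group this means that the group is amenable and unimodular; see \cite[Sec.~4.F]{CH}.

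We rely on three published theorems.

\begin{thm}[Whyte~\cite{Why}]\label{t:whyte}
Quasi-isometric, non-amenable, uniformly separated spaces of bounded geometry are bilipschitz equivalent.
\end{thm}

\begin{thm}[Cornulier~{\cite[Lem.~6.7]{Cor}}]\label{t:trig}
Every connected Lie group is quasi-isometric to a triangulable group.
\end{thm}

\begin{thm}[Delorme~\cite{Del}; see Cornulier and Tessera~\cite{CT} for this form]\label{t:delorme}
Let $\pi$ be a strongly continuous orthogonal representation of a triangulable group $G$ on a Hilbert space $\mathcal H$, with no non-zero invariant vector. Let $b\colon G\to\mathcal H$ be continuous and satisfy $b(hh')=b(h)+\pi(h)b(h')$. Then there are $\xi_n\in\mathcal H$ such that $\pi(h)\xi_n-\xi_n\to b(h)$ uniformly on compact sets.
\end{thm}

\paragraph{The group.}
From now on $G$ is a unimodular triangulable group of dimension $d\geq2$, with Lie algebra $\fg$. The exponential mapping $\fg\to G$ is a diffeomorphism and $\leb$ is invariant under left and right translations. An element $Z\in\fg$ acts on functions by $ZF(g)=\frac{d}{ds}F(g\exp sZ)|_{s=0}$.

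Let $k\geq1$ be the codimension of $[\fg,\fg]$ and fix a basis $E_1,\dots,E_d$ of $\fg$ such that $E_{k+1},\dots,E_d$ span $[\fg,\fg]$. There is a homomorphism $\tau=(t_1,\dots,t_k)\colon G\to\R^k$ with $E_it_j=\delta_{ij}$. We abbreviate
\[
X:=E_1,\qquad t:=t_1.
\]

For $Q\subseteq G$ let $\partial_DQ$ be the set of $x$ for which $B(x,D)$ meets both $Q$ and its complement. As $G$ is amenable and unimodular, there are compact sets $F_n$ of positive measure with $\leb(F_nB(1,2n))\leq(1+\frac1n)\leb(F_n)$; see \cite{EG}. The sets $Q_n:=F_nB(1,n)$ then satisfy
\begin{equation}\label{eq:folner}
\leb(\partial_DQ_n)/\leb(Q_n)\to0\qquad\text{for every }D>0.
\end{equation}

\paragraph{Potentials and flows.}
We will treat many mappings at once, so we work on $G\times J$, where $J$ is a non-empty index set. Derivatives, Lipschitz constants and measurability refer to the first variable, and all bounds are uniform in the second. A function on $G$ is also regarded as a function on $G\times J$. We put $\pi(h)F(g,f):=F(gh,f)$.

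Let $\cB$ be the algebra of bounded real functions $F$ on $G\times J$ such that $\|\pi(h)F-F\|_\infty\to0$ as $h\to1$. Let $\cA$ consist of the bounded smooth functions $F$ for which each derivative $Z_1\cdots Z_rF$, $Z_i\in\fg$, is bounded. Both algebras are preserved by $\pi$, and mollification shows that $\cA$ is dense in $\cB$.

A \emph{potential} is a smooth, possibly unbounded, function $u$ with $Zu\in\cA$ for all $Z\in\fg$. A \emph{flow} is a vector field $z=\sum_lz^lE_l$ with $z^l\in\cA$ and $\sum_lE_lz^l=0$. We write $zu=\sum_lz^lE_lu$.

Fix a smooth $\psi\geq0$ supported in $B(1,1)$ with $\int\psi\,d\leb=1$ and set
\[
Sv:=\int\psi(h)\,\pi(h)v\,d\leb(h).
\]
By moving the derivatives onto $\psi$ we find, for $r\geq1$,
\begin{equation}\label{eq:S}
Z_1\cdots Z_rSv=\int\tilde\psi(h)\,(\pi(h)v-v)\,d\leb(h),
\end{equation}
where $\tilde\psi$ is smooth, supported in $B(1,1)$ and depends only on $Z_1,\dots,Z_r$. Thus, if $v$ is Borel and $\pi(h)v-v$ is bounded uniformly for $h\in B(1,1)$, then $Sv$ is a potential and $Sv-v$ is bounded. If $v$ is bounded, then $Sv\in\cA$. If $v$ is a potential, then $Sv-v\in\cA$.

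\paragraph{Invariant means.}
Let $\cM$ be the set of positive linear functionals $\mu$ on $\cB$ with $\mu(1)=1$ and $\mu\circ\pi(h)=\mu$ for all $h\in G$. It is convex and weak$^*$ compact. We apply means to vector valued functions coordinatewise. By a \emph{face} we mean a non-empty set of the form $\{\mu\in\cM\colon\mu(F)=0\}$ with $0\leq F\in\cB$. A face is convex and compact, and its extreme points are extreme points of $\cM$.

\begin{lemma}\label{l:means}
Let $\mu,\mu_1,\mu_2,\ldots\in\cM$.
\begin{enumerate}[(a)]
\item If $F\in\cA$, $Z\in\fg$ and $z$ is a flow, then $\mu(ZF)=\mu(zF)=0$. If $p$ is smooth and periodic, then $\mu(p(t))=\bar p$.
\item Let $F\in\cB$. If there are $C,D$ such that $|\int_QF(\cdot,f)\,d\leb|\leq C\leb(\partial_DQ)$ for all compact $Q\subseteq G$ and all $f\in J$, then $\mu(F)=0$.
\item Let $m_n\geq0$ be bounded functions on $G$ with $\mu_n(m_n)=1$ and $\lip(m_n)\to0$. Then $F\mapsto\ulim\mu_n(m_nF)$ belongs to $\cM$.
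\end{enumerate}
\end{lemma}
\begin{proof}
(a) The difference quotients defining $ZF$ converge uniformly and have mean zero. Moreover $zF=\sum_lE_l(z^lF)$, and $p(t)-\bar p=X(P(t))$ for a primitive $P$ of $p-\bar p$, which is periodic.

(b) The average of $\pi(h)F$ over $h\in Q_n$ has the same mean as $F$. Its value at $(g,f)$ is the average of $F(\cdot,f)$ over $gQ_n$, which tends to zero uniformly by \eqref{eq:folner}.

(c) The functional is positive and normalised. It is invariant because
\[
|\mu_n(m_n\,\pi(h)F)-\mu_n(m_nF)|=|\mu_n((\pi(h^{-1})m_n-m_n)F)|\leq\lip(m_n)\dist(1,h)\|F\|_\infty.\qedhere
\]
\end{proof}

\section{Proof of the Main Results.}\label{s:main}
We deduce the three theorems from a local statement, Lemma~\ref{l:key}, whose proof occupies Section~\ref{s:geom}. First we explain how a density is turned into a net.

\begin{lemma}\label{l:nets}
Let $N_0$ be a separated net of $G$. There are $c,D>0$ such that for every density $\rho$ there are a separated net $N\subseteq N_0$ of $G$ and a Borel partition $(C_x)_{x\in N}$ of $G$ with
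\[
C_x\subseteq B(x,D)\qquad\text{and}\qquad\rho\leb(C_x)=c\qquad\text{for all }x\in N.
\]
\end{lemma}
\begin{proof}
Choose $0<r_0<r_1$ and a Borel partition $(V_y)_{y\in N_0}$ with $B(y,r_0)\subseteq V_y\subseteq B(y,r_1)$. Put $c:=2\leb(B(1,r_1))$.

Joining points of $N_0$ at distance at most $3r_1$ gives an infinite connected graph of bounded degree. Take a rooted spanning tree and call a vertex \emph{deep} if it has infinitely many descendants. At each deep vertex keep the edge to one deep child and delete the edges to the other deep children. Every component of the resulting forest is a ray with finite trees attached. Walk along the ray, making a tour of each finite tree on the way. This walk visits every vertex of the component, and visits it a bounded number of times.

Divide each $V_y$ into Borel pieces of equal $\rho\leb$-measure, one for each visit to $y$. A component then yields an infinite sequence of pieces. Their measures are bounded below, and consecutive pieces lie at bounded distance. Since $\rho\leb$ has no atoms, we can cut the sequence into consecutive portions of measure $c$, subdividing pieces where necessary. These portions partition $G$ and have uniformly bounded diameter.

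Each portion has volume at least $c/2$, so any $j$ portions together meet at least $j$ of the sets $V_y$. Each portion meets only finitely many $V_y$. By Hall's marriage theorem we can assign to the portions distinct points $x\in N_0$ so that the portion $C_x$ meets $V_x$. These points form the net $N$.
\end{proof}

For $L\geq1$ let $J_L$ be the set of Borel bijections $f\colon G\to G$ which are $L$-quasi-isometries and admit a Borel function $\Jac f\colon G\to[\frac12,2]$ with
\[
\leb(f(E))=\int_E\Jac f\,d\leb\qquad\text{for all Borel sets }E\subseteq G.
\]

\begin{lemma}\label{l:key}
For every $L\geq1$ there are a density $\rho_L$ and $r_L>0$ such that no $f\in J_L$ satisfies $\Jac f=\rho_L$ almost everywhere on $B(1,r_L)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dens}]
Put $s_0:=1$ and choose $g_L\in G$, $L\in\N$, so that $s_L:=\dist(1,g_L)\geq4L(s_{L-1}+r_L)$. The balls $B_L:=B(g_L,r_L)$ are pairwise disjoint. For $I\subseteq\N$ let $\rho^I(g):=\rho_L(g_L^{-1}g)$ if $g\in B_L$ with $L\in I$, and $\rho^I(g):=1$ otherwise.

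Suppose that $I\setminus I'$ is infinite and that a Borel bijective $K$-quasi-isometry $f$ satisfies \eqref{eq:push} with $\rho=\rho^I$ and $\rho'=\rho^{I'}$. Then $f\in J_L$ for all $L\geq K$, with $\Jac f=\rho^I/(\rho^{I'}\circ f)$. For large $L$ the points of $f(B_L)$ have distance between $s_L/(2K)$ and $2Ks_L$ from $1$, so $f(B_L)$ meets no $B_{L'}$ with $L'\neq L$. If in addition $L\in I\setminus I'$, then $\Jac f=\rho^I$ on $B_L$. The mapping $g\mapsto f(g_Lg)$ now contradicts Lemma~\ref{l:key}.

The case in which $I'\setminus I$ is infinite follows by passing to $f^{-1}$. It remains to let $I$ run through the empty set and a family of $2^{\aleph_0}$ infinite sets with pairwise finite intersections.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:poly}]
We first show that every metric space $M$ quasi-isometric to $G$ contains $2^{\aleph_0}$ pairwise non-equivalent separated nets. A quasi-isometry $G\to M$ is bilipschitz on any sufficiently separated net $N_0$ of $G$, and it sends nets of $G$ contained in $N_0$ to separated nets of $M$. So it suffices to find the nets inside $N_0$.

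Apply Lemma~\ref{l:nets} to the densities of Theorem~\ref{thm:dens}. Let $(C_x)_{x\in N}$ and $(C'_x)_{x\in N'}$ correspond to distinct $\rho$ and $\rho'$, and suppose that $\phi\colon N\to N'$ is a bilipschitz bijection. By the isomorphism theorem for measures \cite[Thm.~17.41]{Kec} there are Borel bijections $C_x\to C'_{\phi(x)}$ taking $\rho\leb$ to $\rho'\leb$. Together they form a bijective quasi-isometry which satisfies \eqref{eq:push}, a contradiction.

A connected homogeneous Riemannian manifold is quasi-isometric to the identity component of its isometry group. A virtually polycyclic group is amenable and has a subgroup of finite index which is a cocompact lattice in a connected Lie group \cite[Thms.~3.1 and 4.28]{Rag}. By Theorem~\ref{t:trig}, each of the spaces in Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:poly} is therefore quasi-isometric to a triangulable group. The space is not quasi-isometric to a point or a line, so this group has dimension at least two. The space is amenable, so the group is unimodular. The preceding paragraphs now apply.

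In Theorem~\ref{thm:main}(i) the non-amenable case is Theorem~\ref{t:whyte}. If $M$ is quasi-isometric to $\R$, list the points of a separated net in non-decreasing order of their images in $\R$. By bounded geometry this is a bijective quasi-isometry onto $\Z$, and hence bilipschitz.
\end{proof}

\section{Stretch and volume under quasi-isometries.}\label{s:geom}
In this section we prove Lemma~\ref{l:key}. We fix $L$ and take $J:=J_L$ as the index set in Section~\ref{s:def}. Define $u\colon G\times J\to\R^k$ and $\hat\rho\colon G\times J\to[\frac12,2]$ by
\[
u(\cdot,f):=S(\tau\circ f),\qquad\hat\rho(\cdot,f):=S(\Jac f).
\]
By \eqref{eq:S}, the coordinates $u_1,\dots,u_k$ are potentials and $\hat\rho\in\cA$. The \emph{stretch} of a mean $\mu\in\cM$ and the \emph{maximal stretch} of a face $\cK$ are
\[
A(\mu):=\mu(Xu)\in\R^k,\qquad\Sigma(\cK):=\max_{\mu\in\cK}|A(\mu)|,
\]
where $|\cdot|$ is the Euclidean norm.

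\subsection{A volume formula.}
The first lemma is an analogue for means of the div-curl lemma of Murat and Tartar~\cite{Mur}.

\begin{lemma}\label{l:divcurl}
Let $\mu$ be an extreme point of $\cM$, $v$ be a potential and $z$ be a flow. Then $\mu(E_lv)=0$ for $l>k$ and
\[
\mu(zv)=\sum_{l=1}^d\mu(z^l)\,\mu(E_lv).
\]
\end{lemma}
\begin{proof}
Identify $\cB$ with the continuous functions on its spectrum $\Omega$. Then $G$ acts on $\Omega$, the mean $\mu$ is an invariant Radon probability measure, and $\pi$ extends to a strongly continuous orthogonal representation on $L^2(\mu)$. The invariant vectors are the constants. Indeed, a non-constant invariant vector has a superlevel set of measure strictly between $0$ and $1$. Conditioning on this set and on its complement would split $\mu$ into two distinct invariant means.

The function $\ell(h):=\mu(\pi(h)v-v)$ is a continuous homomorphism $G\to\R$. It is therefore a potential, and $Z\ell$ is the constant $\mu(Zv)$. This constant vanishes for $Z\in[\fg,\fg]$, which is the first assertion.

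The mapping $b(h):=\pi(h)v-v-\ell(h)$ takes values in the orthogonal complement of the constants and satisfies the hypotheses of Theorem~\ref{t:delorme}. Since $\cA$ is dense in $L^2(\mu)$, there are $F_n\in\cA$ such that the potentials $v_n:=v-\ell-F_n$ satisfy
\[
\sup_{h\in B(1,1)}\|\pi(h)v_n-v_n\|_{L^2(\mu)}\to0.
\]
By \eqref{eq:S}, $E_lSv_n\to0$ in $L^2(\mu)$ for every $l$, and so $\mu(zSv_n)\to0$. On the other hand, $Sv_n-(v-\ell)\in\cA$. Hence Lemma~\ref{l:means}(a) gives $\mu(zSv_n)=\mu(zv)-\mu(z\ell)$ for every $n$. We conclude that $\mu(zv)=\mu(z\ell)$, which is the required formula.
\end{proof}

\begin{lemma}\label{l:volume}
There is $\bw\in\cA^k$ with the following properties:
\begin{enumerate}[(i)]
\item $\mu(\cos(t/R)\,\bw)=0$ for all $\mu\in\cM$ and $R>0$;
\item $\mu(\hat\rho)=\langle A(\mu),\mu(\bw)\rangle$ for every extreme point $\mu$ of $\cM$.
\end{enumerate}
\end{lemma}
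\begin{proof}
For $f\in J$ and $1\leq i\leq k$ put $\nu:=(\Jac f)\leb$ and
\[
T_i(x):=f^{-1}(f(x)\exp E_i).
\]
The Borel bijection $T_i$ preserves $\nu$, because right translations preserve $\leb$. It moves points by at most a constant $D$ independent of $f$, and
\begin{equation}\label{eq:shift}
\tau\circ f\circ T_i=\tau\circ f+\mathbf e_i,
\end{equation}
where $\mathbf e_i$ is the $i$-th standard basis vector of $\R^k$.

We convert $T_i$ into a flow. For $x\in G$ and $y=x\exp\xi$ write $x_s:=x\exp s\xi$ and define the vector field
\[
W_{x,y}(g):=\int_0^1\psi(x_s^{-1}g)\,\Ad(g^{-1}x_s)\xi\,ds\in\fg.
\]
Differentiating $S\phi(x_s)=\int\phi(x_sh)\psi(h)\,d\leb(h)$ in $s$ shows that
\begin{equation}\label{eq:W}
\int W_{x,y}\phi\,d\leb=S\phi(y)-S\phi(x)\qquad\text{for every smooth }\phi\colon G\to\R.
\end{equation}
The field $W_{x,y}$ is a left translate of $W_{1,x^{-1}y}$. So there is $D'\geq D+1$ such that, for $\dist(x,y)\leq D$, it is supported in $B(x,D')$, with uniform bounds on its coefficients and on each of their derivatives. It follows that
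\[
w_i(\cdot,f):=\int W_{x,T_i(x)}\,d\nu(x)
\]
has coefficients in $\cA$. For compactly supported $\phi$ we have $\int w_i\phi\,d\leb=\int(S\phi\circ T_i-S\phi)\,d\nu=0$. Since $G$ is unimodular, integration by parts shows that $w_i$ is a flow.

Let $Q\subseteq G$ be compact. We write $\approx$ for equality up to $C\leb(\partial_{D'}Q)$, with $C$ independent of $Q$ and $f$. Then
\[
\int_Qw_iu\,d\leb\approx\int_Q(Su\circ T_i-Su)\,d\nu\approx\nu(Q)\,\mathbf e_i\approx\int_Q\hat\rho\,d\leb\;\mathbf e_i.
\]
For the first step use \eqref{eq:W}: unless $x\in\partial_{D'}Q$, the ball $B(x,D')$ is contained in $Q$ or disjoint from it. For the second use \eqref{eq:shift} and note that $Su-\tau\circ f$ is bounded, that $T_i$ preserves $\nu$ and that $T_i(Q)\triangle Q\subseteq\partial_{D'}Q$. The third holds because $\int_Q\hat\rho\,d\leb=\int\psi(h)\nu(Qh)\,d\leb(h)$. Lemma~\ref{l:means}(b) now gives
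\begin{equation}\label{eq:dual}
\mu(w_iu_j)=\delta_{ij}\,\mu(\hat\rho)\qquad\text{for all }\mu\in\cM.
\end{equation}

Set $\bw:=(w_1^1,\dots,w_k^1)$ and observe that $w_i^1=w_it$. Then $\cos(t/R)\,w_i^1=w_i(R\sin(t/R))$, so (i) follows from Lemma~\ref{l:means}(a).

Let $\mu$ be extreme and consider the $k\times k$ matrices $\mathsf P=(\mu(w_i^l))_{i,l}$ and $\mathsf Q=(\mu(E_lu_j))_{l,j}$. By Lemma~\ref{l:divcurl} and \eqref{eq:dual}, $\mathsf{PQ}$ is $\mu(\hat\rho)$ times the identity. As $\mu(\hat\rho)\neq0$, the same is true of $\mathsf{QP}$. The top left entry of $\mathsf{QP}$ is $\langle A(\mu),\mu(\bw)\rangle$, which proves (ii).
\end{proof}

\subsection{A dichotomy.}
In the next lemma two means with the same flux $\mu(\bw)$ take the place of two adjacent cubes.

\begin{lemma}\label{l:dich}
Let $\Lambda:=1+\sup|\bw|$ and $\varepsilon>0$. Let $\cK$ be a face and let $\mu^+,\mu^-\in\cK$ satisfy $\mu^+(\bw)=\mu^-(\bw)$. Put $A_0:=\frac12(A(\mu^+)+A(\mu^-))$. Then one or both of the following hold:
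\begin{enumerate}
\item $|\mu^+(\hat\rho)-\mu^-(\hat\rho)|<\varepsilon$;
\item $\Sigma(\cK)^2\geq|A_0|^2+\varepsilon^2/(4\Lambda^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta(\mu):=\mu(\hat\rho)-\langle A_0,\mu(\bw)\rangle$. At an extreme point $\mu$ of $\cK$, Lemma~\ref{l:volume}(ii) gives $|\Delta(\mu)|\leq\Lambda|A(\mu)-A_0|$, and therefore
\[
\Delta(\mu)^2\leq\Lambda^2\bigl(\Sigma(\cK)^2-2\langle A(\mu),A_0\rangle+|A_0|^2\bigr).
\]
The left side is convex in $\mu$, the right side is affine, and both are continuous. By the Krein--Milman theorem the inequality holds throughout $\cK$. Applying it to $\mu^+$ and $\mu^-$ we get
\begin{align*}
(\mu^+(\hat\rho)-\mu^-(\hat\rho))^2&=(\Delta(\mu^+)-\Delta(\mu^-))^2\\
&\leq2\Delta(\mu^+)^2+2\Delta(\mu^-)^2\leq4\Lambda^2\bigl(\Sigma(\cK)^2-|A_0|^2\bigr).\qedhere
\end{align*}
\end{proof}

\subsection{Thin sets which determine the stretch.}
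To iterate the dichotomy we need to read off the stretch from a small part of $G$, leaving the rest free for a new oscillation. This is the only place where we use $d\geq2$.

\begin{lemma}\label{l:coord}
There are smooth functions $x_+,x_-$ on $G$, numbers $\lambda_+,\lambda_-\geq0$ and $Y\in\fg$ with $Yt=0$ such that, for each $Z\in\fg$, the function $Zx_\pm$ is a constant multiple of $e^{\pm\lambda_\pm t}$, and
\[
Xx_\pm=0,\qquad Yx_\pm=e^{\pm\lambda_\pm t}.
\]
\end{lemma}
\begin{proof}
If $k\geq2$, take $x_+=x_-=t_2$, $\lambda_\pm=0$ and $Y=E_2$.

Let $k=1$. Then $\fh:=[\fg,\fg]$ is a non-zero nilpotent ideal and $\fh=[X,\fh]+[\fh,\fh]$. So $\ad X$ acts surjectively on $\fh/[\fh,\fh]$, and its eigenvalues there are real and non-zero. The successive quotients of the lower central series of $\fh$ are quotients of tensor powers of $\fh/[\fh,\fh]$. Hence every eigenvalue of $\ad X$ on $\fh$ is a non-empty sum of eigenvalues on $\fh/[\fh,\fh]$. By unimodularity $\ad X$ has trace zero, so both signs occur on $\fh/[\fh,\fh]$.

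We thus obtain $\lambda_\pm>0$ and linearly independent functionals $\chi_\pm$ on $\fh$ which vanish on $[\fh,\fh]$ and satisfy $\chi_\pm\circ\ad X=\pm\lambda_\pm\chi_\pm$. Choose $Y\in\fh$ with $\chi_+(Y)=\chi_-(Y)=1$. Every element of $G$ is uniquely of the form $h\exp sX$ with $h\in\ker t$, and $\chi_\pm$ integrate to homomorphisms $\tilde\chi_\pm\colon\ker t\to\R$. Put $x_\pm(h\exp sX):=\tilde\chi_\pm(h)$. Then $Xx_\pm=0$, and for $Z\in\fh$ we have $Zx_\pm=\chi_\pm(e^{t\ad X}Z)=\chi_\pm(Z)e^{\pm\lambda_\pm t}$.
\end{proof}

\begin{lemma}\label{l:weight}
For every $\eta>0$ there are bounded $\eta$-Lipschitz functions $m\colon G\to[0,\infty)$ and $\beta\colon G\to[0,1]$ with $m\beta=0$ such that every $\mu\in\cM$ satisfies
\[
\mu(m)=1,\qquad\mu(\beta)\geq\tfrac78,\qquad|\mu(m\,Xu)-A(\mu)|\leq\eta.
\]
\end{lemma}
\begin{proof}
Fix smooth $1$-periodic functions $p_0\geq0$ and $0\leq p_1\leq1$ with $p_0p_1=0$, $\bar p_0=1$ and $\bar p_1=\frac9{10}$. We use two parameters: first a small $\delta>0$, and then a large $T>4/\delta$.

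On the slab $jT<t<(j+1)T$, $j\in\Z$, define
\[
\theta:=\delta\bigl(e^{-\lambda_+(j+1)T}x_++e^{\lambda_-jT}x_-\bigr).
\]
By Lemma~\ref{l:coord} we have $X\theta=0$ and
\[
Y\theta=q(t):=\delta\bigl(e^{-\lambda_+((j+1)T-t)}+e^{-\lambda_-(t-jT)}\bigr).
\]
The function $q$ is $T$-periodic and bounded away from zero. Each derivative $Z_1\cdots Z_r\theta$, $r\geq1$, is bounded by $\delta$ times a constant which does not depend on $j$, $\delta$ or $T$.

Suppose that $\zeta$ is smooth, $T$-periodic and zero near $T\Z$, and that $p$ is smooth and $1$-periodic. Then $\zeta(t)p(\theta)\in\cA$. If $P'=p-\bar p$, then also $\zeta(t)P(\theta)/q(t)\in\cA$, and its $Y$-derivative is $\zeta(t)(p(\theta)-\bar p)$. So Lemma~\ref{l:means}(a) yields
\begin{equation}\label{eq:product}
\mu(\zeta(t)p(\theta))=\bar\zeta\,\bar p\qquad\text{for all }\mu\in\cM.
\end{equation}

Choose smooth, $T$-periodic, $2\delta$-Lipschitz functions $\zeta_0,\zeta_1\colon\R\to[0,1]$ as follows. The function $\zeta_0$ vanishes near $T\Z$ and equals $1$ at distance at least $1/\delta$ from $T\Z$. The function $\zeta_1$ vanishes within distance $1/\delta$ of $T\Z$ and equals $1$ at distance at least $2/\delta$. Define
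\[
m:=1+\zeta_0(t)(p_0(\theta)-1),\qquad\beta:=\zeta_1(t)p_1(\theta).
\]
Then $m\geq0$ and $m\beta=0$. The Lipschitz constants of $m$ and $\beta$ are $O(\delta)$ uniformly in $T$, and we fix $\delta$ so that they are at most $\eta$. By \eqref{eq:product}, $\mu(m)=1$ and $\mu(\beta)\geq\frac9{10}(1-\frac4{\delta T})$, which is at least $\frac78$ for large $T$.

Let $P_0$ be a fixed primitive of $p_0-1$ and put $a:=\zeta_0'(t)P_0(\theta)/q(t)\in\cA$. Since
\[
Xm=\zeta_0'(t)(p_0(\theta)-1)=Ya,
\]
the vector field $mX-aY$ is a flow. For extreme $\mu$, Lemma~\ref{l:divcurl} gives
\[
\mu(m\,Xu)-\mu(a\,Yu)=\mu(Xu)-\mu(a)\mu(Yu),
\]
and so $|\mu(m\,Xu)-A(\mu)|\leq2\mu(|a|)\sup|Yu|$. Wherever $\zeta_0'\neq0$ we have $\zeta_1=0$ and $q\geq\delta\exp(-\max\{\lambda_+,\lambda_-\}/\delta)$. Thus $|a|\leq C_\delta(1-\zeta_1(t))$ with $C_\delta$ independent of $T$, and $\mu(|a|)\leq4C_\delta/(\delta T)$. For large $T$ the last inequality of the lemma therefore holds at all extreme points of $\cM$. By the Krein--Milman theorem it holds on all of $\cM$.
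\end{proof}

\subsection{Iterating Lemma~\ref{l:dich}.}
For a density $\rho$ we consider the means which only see places where the Jacobian agrees with $\rho$:
\[
\cK(\rho):=\{\mu\in\cM\colon\mu(|\hat\rho-S\rho|)=0\}.
\]
We build densities from small scales to large ones. Each new scale will therefore \emph{lower} the maximal stretch by a definite amount.

\begin{lemma}\label{l:iterate}
There is a density $\rho$ with $\cK(\rho)=\emptyset$.
\end{lemma}
\begin{proof}
Assume that all the sets $\cK(\rho)$ are non-empty, so that they are faces, and put $\varphi:=1/(200\Lambda^2)$. We show that for every density $\rho$ there is a density $\sigma$ with
\begin{equation}\label{eq:drop}
\Sigma(\cK(\sigma))^2<\Sigma(\cK(\rho))^2-\varphi.
\end{equation}
Repeating this finitely often would make a square negative, which is the desired contradiction.

\emph{Step 1: keeping $\rho$ on a thin set.} Let $m_n,\beta_n$ be given by Lemma~\ref{l:weight} for $\eta=1/n$. The set
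\[
\cK_n:=\{\mu\in\cM\colon\mu(m_n|\hat\rho-S\rho|)=0\}
\]
contains $\cK(\rho)$ and is a face. Choose $\mu_n\in\cK_n$ with $|A(\mu_n)|=\Sigma(\cK_n)$. By Lemma~\ref{l:means}(c), the formula $\mu(F):=\ulim\mu_n(m_nF)$ defines an element of $\cM$. It lies in $\cK(\rho)$, and Lemma~\ref{l:weight} gives $A(\mu)=\ulim A(\mu_n)$. Hence $\ulim\Sigma(\cK_n)\leq\Sigma(\cK(\rho))$. We fix $n\geq100$ with
\begin{equation}\label{eq:inherit}
\Sigma(\cK_n)^2<\Sigma(\cK(\rho))^2+\varphi.
\end{equation}

\emph{Step 2: an oscillation outside the thin set.} For $R\in\N$ let $c_R:=\frac12(3+\cos(t/R))$. Define the density $\sigma_R$ to be $c_R$ on $\{\beta_n>1/n\}$ and $\rho$ elsewhere.

If $m_n(g)>0$, then $\beta_n(g)=0$ and $\beta_n\leq1/n$ on $B(g,1)$, so $S\sigma_R(g)=S\rho(g)$. Consequently $\cK(\sigma_R)\subseteq\cK_n$. If $\beta_n(g)>2/n$, then $\sigma_R=c_R$ on $B(g,1)$. At all other points we use $|S\sigma_R-c_R|\leq1$. This shows that
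\[
|S\sigma_R-c_R|\leq1-\beta_n+\frac2n+\frac{\lip(t)}R\qquad\text{on }G.
\]
Choose $\mu'_R\in\cK(\sigma_R)$ with $|A(\mu'_R)|=\Sigma(\cK(\sigma_R))$. By Lemma~\ref{l:means}(a) we have $\mu'_R(\cos(t/R))=0$ and $\mu'_R(\cos(t/R)\,c_R)=\frac14$. Therefore
\begin{equation}\label{eq:osc}
\mu'_R(\cos(t/R)\,\hat\rho)=\mu'_R(\cos(t/R)\,S\sigma_R)\geq\frac14-\frac18-\frac1{50}-\frac{\lip(t)}R,
\end{equation}
which exceeds $\frac1{10}$ for large $R$.

\emph{Step 3: the dichotomy.} Taking limits in $R$, define
\[
\mu^\pm(F):=\ulim\mu'_R\bigl((1\pm\cos(t/R))F\bigr).
\]
By Lemma~\ref{l:means}(c) these are invariant means. They belong to $\cK_n$, because every $\mu'_R$ does and the weights lie between $0$ and $2$. Lemma~\ref{l:volume}(i) gives $\mu^+(\bw)=\mu^-(\bw)$, whereas \eqref{eq:osc} gives $\mu^+(\hat\rho)-\mu^-(\hat\rho)\geq\frac15$. So the first alternative of Lemma~\ref{l:dich} fails for $\varepsilon=\frac15$, and the second one holds. Here $A_0=\ulim A(\mu'_R)$, and we obtain
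\[
\ulim\Sigma(\cK(\sigma_R))^2=|A_0|^2\leq\Sigma(\cK_n)^2-2\varphi.
\]
In view of \eqref{eq:inherit}, some $\sigma=\sigma_R$ satisfies \eqref{eq:drop}.
\end{proof}

\subsection*{Proof of Lemma~\ref{l:key}.}
Let $\rho_L$ be the density provided by Lemma~\ref{l:iterate}, and suppose that no radius $r_L$ has the required property. Then for every $n$ there is $f_n\in J$ with $\Jac f_n=\rho_L$ almost everywhere on $Q_nB(1,1)$. Thus $\hat\rho(\cdot,f_n)=S\rho_L$ on $Q_n$. By \eqref{eq:folner} and unimodularity,
\[
\mu(F):=\ulim\frac1{\leb(Q_n)}\int_{Q_n}F(\cdot,f_n)\,d\leb
\]
is an invariant mean. It belongs to $\cK(\rho_L)$, which is empty. This contradiction proves the lemma.\qed

\section{Discussion and open problems.}
Our results leave the following question about general groups unanswered.

\begin{quest}
Does every finitely generated amenable group which is not virtually cyclic contain two bilipschitz non-equivalent separated nets?
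\end{quest}

The main obstacle for our method is the passage from $\mathsf{PQ}$ to $\mathsf{QP}$ in Lemma~\ref{l:volume}. It works because, by Theorem~\ref{t:delorme}, the homomorphisms to $\R$ account for all of the reduced cohomology, so that both matrices are square. The analogue of that theorem fails for $\Z\wr\Z$; see \cite{Sha}.

Our argument also gives no bound on the radii $r_L$ in Lemma~\ref{l:key}. In Euclidean space, Dymond and Kalu\v za~\cite{DK} control the scales at every step of the iteration, and in this way they exclude bijections whose distortion is allowed to grow like a small power of a logarithm.

\begin{quest}
How large must $r_L$ be in terms of $L$, and how does this depend on the group $G$?
\end{quest}

\end{document}
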